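# The supercritical contact process on transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every infinite transitive graph the supercritical contact process satisfies the exponential estimates known on $\mathbb Z^d$. In particular, started from full occupancy, it converges exponentially fast to its upper invariant measure. On every amenable transitive graph we also prove complete convergence throughout the supercritical phase, so the thresholds for weak and strong survival coincide.

## 1. Introduction

Let $G$ be an infinite, connected, locally finite, vertex-transitive graph, with vertex set $V$, degree $d$ and root $o$. In the contact process with rate $\lambda$, each infected vertex recovers at rate $1$ and infects each neighbour at rate $\lambda$. Write $A_t$ for the infected set at time $t$ when the initial set is $A$, and $A^x_t$ when $A=\{x\}$. Let $\tau^A$ be the extinction time and $\bar\nu$ the upper invariant measure.

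The process started from $o$ *survives* if $\mathbb P(\tau^{o}=\infty)>0$. It *survives strongly* if, with positive probability, $o$ is infected at arbitrarily large times. Let $\lambda_1\le\lambda_2$ be the corresponding thresholds. The graph is *amenable* if $\inf|\partial F|/|F|=0$, the infimum being over finite nonempty $F\subset V$.

**Theorem 1.** For every $\lambda>\lambda_1$ there are $c,C>0$ such that, for all finite $A\subset V$ and all $t\ge0$,
$$\mathbb P(\tau^A<\infty)\le e^{-c|A|},\qquad \mathbb P(t<\tau^A<\infty)\le Ce^{-ct}.$$

**Theorem 2.** If $G$ is amenable, then $\lambda_1=\lambda_2$. Moreover, for every $\lambda>\lambda_1$:

1. for every $A\subset V$, the law of $A_t$ converges weakly to $\mathbb P(\tau^A<\infty)\,\delta_\emptyset+\mathbb P(\tau^A=\infty)\,\bar\nu$;
2. for some $r$, the process survives in the $r$-neighbourhood of every bi-infinite geodesic.

By duality, the second bound in Theorem 1 says that the process started from $V$ converges to $\bar\nu$ exponentially fast. This answers Question 2 of Bethuelsen [2] for transitive graphs. By the remark following that question, it also shows that the threshold $\lambda_T$ of his Question 1 equals $\lambda_1$ on these graphs.

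Lyons [15] suggested that a transitive graph might have no phase of weak survival if and only if it is amenable; see also the discussion in Swart [21]. Theorem 2 shows that amenability rules out such a phase. I do not prove the converse, and I do not treat $\lambda=\lambda_1$.

**Previous results.** On $\mathbb Z^d$, the exponential estimates and complete convergence follow from Durrett and Griffeath [8] for $d=1$ and from Bezuidenhout and Grimmett [3] in general; see [13, §I.2]. These proofs use the geometry of the lattice. On general graphs, complete convergence [19] and the second bound of Theorem 1 [2] were known for $\lambda>\lambda_1(\mathbb Z)$.

Regular trees of degree at least three have $\lambda_1<\lambda_2$, by work of Pemantle, Liggett and Stacey; see [13, §I.4], and [18] for nontransitive trees. Swart [21] proved that on nonamenable Cayley graphs survival forces $\mathbb E|A^o_t|$ to grow exponentially. Subcritical sharpness on transitive graphs is due to Aizenman and Jung [1].

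For unoriented percolation, the analogue of Theorem 2 is the uniqueness theorem of Burton and Keane [4]. The analogue of Theorem 1 was recently proved by Diskin, Easo, Radhakrishnan, Sudakov and Tassion [6]. Both arguments use that connection is a symmetric relation, which fails for infection paths.

**Method.** Section 2 shows that a small increase of $\lambda$ lets us treat sparse subpopulations as independent, in a weak stochastic order. Sections 3 and 4 use this to build subpopulations of mean size $m$ whose position is spread over $m^{100}$ vertices. Spreading and then regrowing multiplies the population, which settles the nonamenable case (Section 5). Duality lets us make this branching mechanism symmetric. On an amenable graph we can then confine it to a finite set (Section 6), and block arguments finish the proof (Section 7).

The classical ideas used are sprinkling [11], Nash inequalities on groups [5], the expanding subgraphs of Komlós and Szemerédi [12], and second moments of weighted particles [10].

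**Conventions.** Fix $\lambda_1<\lambda_*<\lambda$ and $\kappa\in(0,1/2]$ with $e^{6\kappa}\lambda_*\le\lambda$. Constants $c,C$ may depend on these and on $G$.

For a kernel $\mu$, write $(f\mu)(y)=\sum_xf(x)\mu(x,y)$, and let $\mu^*$ be the transpose. We write $f(B)=\sum_{x\in B}f(x)$, and $\|\cdot\|$ for the $\ell^2$ norm or operator norm. "Invariant" refers to $\operatorname{Aut}(G)$.

We use the graphical representation and self-duality,
$$\mathbb P(A_t\cap B=\emptyset)=\mathbb P(A\cap B_t=\emptyset).\tag{1}$$
Counting infection paths gives
$$\mathbb E|A^x_t|\le e^{\lambda dt},\qquad \mathbb P(A^x\text{ reaches distance }\rho\text{ by time }t)\le e^{Ct-\rho}.\tag{2}$$

Let $\Delta(x)$ be the left Haar measure of the stabiliser of $x$, normalised by $\Delta(o)=1$. The ratio $\Delta(y)/\Delta(x)$ is invariant, and every invariant kernel $\mu\ge0$ satisfies the mass-transport principle
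$$\sum_x\mu(x,o)=\sum_x\mu(o,x)\Delta(x).\tag{3}$$
The graph is *unimodular* if $\Delta\equiv1$. Amenable transitive graphs are unimodular. See [16, Chapter 8].

## 2. Independence from sprinkling

For random sets, write $X\succeq Y$ if $\mathbb P(X\cap B=\emptyset)\le\mathbb P(Y\cap B=\emptyset)$ for every finite $B$, and hence for every $B$. By (1), $X\succeq Y$ implies $X_t\succeq Y_t$.

Let $\Pi(f)$ contain each $x$ independently with probability $1-e^{-f(x)}$. Taking $B=\Pi(g)$ shows that $X\succeq Y$ implies $\mathbb Ee^{-g(X)}\le\mathbb Ee^{-g(Y)}$.

An *increment* of a function is its change when one point is added. In this section the rate $\lambda$ and $\kappa\in(0,1/2]$ are arbitrary. Put $q=(e^{2\kappa}-1)/(2\kappa)\in(1,2)$. Let $P_t,\mathcal L$ be the semigroup and generator on finite sets at rate $\lambda$, and $P'_t,\mathcal L'$ those at rate $e^{2\kappa}\lambda$.

**Lemma 3.** (a) Let $\Phi\ge0$ be increasing, and suppose $P_u\Phi$ has increments at most $2\kappa$ for all $u\le t$. Then $P'_{t/q}e^{-\Phi}\le e^{-P_t\Phi}$.

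(b) Let $\mathrm{Poi}(\rho)$ be a Poisson process of finite intensity $\rho$ on a countable set. If $\Phi\ge0$ is increasing with increments at most $1$, then
$$\mathbb Ee^{-\Phi(\mathrm{Poi}(\rho))}\le \exp\big(-\mathbb E\Phi(\mathrm{Poi}(\rho/2))\big).$$

*Proof.* (a) For $z\in[0,2\kappa]$ we have $e^z-1\le qz\le e^{2\kappa}(1-e^{-z})$. Apply the first inequality to recoveries and the second to infections. This gives $\mathcal L'e^{-\Psi}\le-qe^{-\Psi}\mathcal L\Psi$ whenever $\Psi$ has increments in $[0,2\kappa]$. So the bounded function $v_s=\exp(-P_{qs}\Phi)$ satisfies $\partial_sv_s\ge\mathcal L'v_s$, and therefore $P'_sv_0\le v_s$.

(b) Put $\Phi_s(\eta)=\mathbb E\Phi(\eta+\mathrm{Poi}(s\rho/2))$. Since $1-e^{-z}\ge z/2$ on $[0,1]$, the derivative of $s\mapsto\mathbb E\exp(-\Phi_{1-s}(\mathrm{Poi}(s\rho)))$ is nonpositive. ∎

A *curve* at rate $\lambda$ is a collection of random sets $(X(t))_{0\le t\le T}$ such that
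$$X(s)_{t-s}\succeq X(t)\qquad\text{for all }s\le t.$$
Only the marginal laws matter. A curve remains a curve at every larger rate.

Curves can be concatenated at stopping times. We may run the contact process, deleting vertices in a non-anticipating way, until a stopping time. Given the past, we may then follow any curve that starts inside the current set, for a duration determined by the past. Finitely many such phases produce a curve.

To see this, put $h(u,A)=\mathbb P(A_u\cap B\ne\emptyset)$. The curve property says that $s\mapsto\mathbb Eh(t-s,X(s))$ is nonincreasing on $[0,t]$ for all $t$ and $B$. The contribution of each phase to this function is nonincreasing.

**Lemma 4 (superposition).** Let $X^x$, $x\in V$, be curves at rate $\lambda$ of common duration $T$. Suppose $f\ge0$ satisfies
$$\sum_xf(x)\,\mathbb P(y\in X^x(t))\le\kappa\qquad\text{for all }y,t.\tag{4}$$
Let $Y(t)$ be the union, over $x$, of $\mathrm{Poisson}(f(x))$ many copies of $X^x(qt)$, everything being independent. Then $Y$ is a curve at rate $e^{2\kappa}\lambda$ on $[0,T/q]$.

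*Proof.* Put $\Phi_t(B)=\sum_xf(x)\mathbb P(X^x(t)\cap B\neq\emptyset)$, so that $\mathbb P(Y(t)\cap B=\emptyset)=e^{-\Phi_{qt}(B)}$. By (1), $\Phi_{s+u}\le P_u\Phi_s$. By (4), (2) and additivity of the contact process, $P_u\Phi_s$ has increments at most $\kappa e^{\lambda du}$. For $u\le(\log2)/(\lambda d)$, Lemma 3(a) therefore gives
$$P'_{u/q}e^{-\Phi_s}\le e^{-\Phi_{s+u}}.$$
Iteration extends this to all $u$, and by (1) this is the claim. ∎

A *family* is a collection of curves $X^x$ of common duration, with $X^x(0)\subset\{x\}$, whose laws are equivariant under $\operatorname{Aut}(G)$. Its *load* is $\sup_t\sum_x\mathbb P(o\in X^x(t))$. On a unimodular graph this equals $\sup_t\mathbb E|X^o(t)|$, by (3).

## 3. Growing to a given size at a given time

**Lemma 5.** Suppose that, for some $\Delta_0\ge1$, the process at rate $\lambda_*$ from $o$ has probability $\theta>0$ of surviving without ever infecting a vertex with $\Delta>\Delta_0$. Then there are $c_0>0$ and $C_0\ge1$ with the following property. For every $N\geq1$ there is a family $\mathcal G_N$ at rate $e^{2\kappa}\lambda_*$ such that:

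- its load is at most $C_0N$ and its duration is at most $e^{C_0N}$;
- its final set has exactly $N$ vertices with probability $c_0$, and is otherwise empty.

*Proof.* Let $M\ge2$. Let $Z$ be the process at rate $\lambda_*$ from $o$, sent to $\emptyset$ as soon as it infects a vertex with $\Delta>\Delta_0$ or reaches size $M$. For other starting points define $Z$ by equivariance. Let $\sigma$ be the time at which size $M$ is reached, with $\sigma=\infty$ unless this happens strictly before the first kind of killing.

A set of size less than $M$ dies in unit time with probability at least $e^{-CM}$. Hence $\mathbb P(\sigma<\infty)\ge\theta$. Choose $t$ with $\mathbb P(\sigma\le t)=\theta/2$. Then $\mathbb P(Z(u)\ne\emptyset)\ge\theta/2$ for $u\le t$, which also gives $t\le e^{CM}$. Let $\ell=\max_{u\le t}\mathbb E|Z(u)|$, attained at $u=s$.

For $u\le t$ consider the following family: run $Z$ for time $u$, keep one uniform vertex, and run a fresh $Z$ from it for time $s$. Its mean size is always at most $\ell$, so its load is at most $\Delta_0^2\ell$ by (3). Its final set has size at most $M$ and mean size at least $\theta\ell/2$.

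Given a set $D$ of size $M$, superpose this family with $f=\kappa1_D/(\Delta_0^2\ell)$. We obtain a curve starting inside $D$, of duration $(u+s)/q$ and mean size at most $M$.

Let $Y$ be its final set. The number of copies covering $y$ is Poisson with some mean $\rho(y)\le\kappa$, and $\sum_y\rho(y)\ge cM$. Thus $\mathbb E|Y|\ge cM/2$. Bounding $|Y|$ by the sum of the sizes of the copies gives $\mathbb E|Y|^2\le2M^2$. By the Paley–Zygmund inequality, $\mathbb P(|Y|\ge c'M)\ge c'$.

Choose $t_1\in\{t/2,t\}$ with $\mathbb P(t_1-t/2\le\sigma\le t_1)\ge\theta/4$. Run $Z$ until time $\sigma\wedge t_1$. If $\sigma$ lies in this interval, continue from the set of size $M$ just reached, using the curve above with $u=q(t_1-\sigma)\le t$. Otherwise delete everything.

This ends at the deterministic time $t_1+s/q$ and has load at most $\Delta_0^3M$. Take $M=\lceil N/c'\rceil$. At the end keep a uniform $N$-subset if there is one, and use an independent deletion to make the success probability exactly $c_0=c'\theta/4$. ∎

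## 4. Walkers

In this section $G$ is unimodular. So Lemma 5 applies with $\theta$ the survival probability at rate $\lambda_*$, and invariant Markov kernels are doubly stochastic. Let $S$ be the kernel of simple random walk with holding probability $1/2$.

**Lemma 6.** If $\Gamma_1,\dots,\Gamma_k$ are invariant Markov kernels with entries at most $1/n$, then $S\Gamma_1\cdots S\Gamma_k$ has entries at most $C/(n\sqrt k)$.

*Proof.* Let $f$ be a probability vector with $\|f\|^2\le1/n$, and let $\Gamma$ be one of the kernels. Put $g=fS$ and $\delta=\|f\|^2-\|g\Gamma\|^2$. Since $0\le S\le I$, we have $\langle g,g(I-Q)\rangle\le\delta$ both for $Q=S$ and for $Q=\Gamma\Gamma^*$.

Using Haar measure, define an invariant pseudometric on $V$ by
$$\varrho(x,y)^2=\int_{\operatorname{Aut}(G)}(g(hx)-g(hy))^2\,dh.$$
For both choices of $Q$,
$$\sum_yQ(o,y)\varrho(o,y)^2=2\langle g,g(I-Q)\rangle\le2\delta.$$
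Join two vertices when their $\varrho$-distance is at most $r=2\sqrt{d\delta}$. Taking $Q=S$ shows that the resulting graph contains $G$. Taking $Q=\Gamma\Gamma^*$ and using Markov's inequality shows that its closed neighbourhoods have at least $n/2$ vertices.

On the other hand, $\sum_y\int g(ho)g(hy)\,dh=1$, and each $y$ with $\varrho(o,y)\le\|g\|$ contributes at least $\|g\|^2/2$. So there are at most $2/\|g\|^2$ such vertices.

Suppose $r\le\|g\|$. The new graph is then locally finite, infinite and connected. By considering every third vertex of a geodesic, its ball of radius $j=\lfloor\|g\|/r\rfloor$ has at least $jn/6$ vertices. Hence $r\ge n\|g\|^3/24$. This also holds when $r>\|g\|$, because $n\|g\|^2\le1$.

Let $a_i$ be the squared norm of a row of $S\Gamma_1\cdots S\Gamma_i$. We have $a_1\le1/n$, and we have just shown that $a_i-a_{i+1}\ge cn^2a_{i+1}^3$. Thus $(na_i)^{-2}$ increases by at least a constant at each step, and $a_i\le C/(n\sqrt i)$. The same argument applies to columns. Split the product in the middle and apply Cauchy–Schwarz. ∎

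An *$S$-step* from $x$ is the following curve. Sample $x'\sim S(x,\cdot)$, run the process at rate $\lambda_*$ inside $\{x,x'\}$ for unit time, and keep only $x'$ if it is infected. By an independent deletion, make the success probability a constant $p_0$ not depending on $x'$. The load is at most $2$.

Put $p=\min(p_0\theta/8,\,c_0/2)$. An *$(m,K)$-walker* is a family such that:

- its load is at most $m$;
- its final set is a single vertex with probability $p$, and is otherwise empty;
- the conditional law $\mu(x,\cdot)$ of this vertex, called its *kernel*, has entries at most $1/(Km)$.

A success probability above $p$ can always be reduced to $p$.

**Lemma 7.** For every $K$ there is an integer $m\ge2$ and an $(m,K)$-walker at rate $e^{2\kappa}\lambda_*$.

*Proof.* Fix a large $k$. A *trial* is an $S$-step followed by the process at rate $\lambda_*$ for time $t_0$. It succeeds if it ends nonempty. A *round* from an $n$-set $D$ proceeds as follows.

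1. Superpose trials with $f=(J/n)1_D$.
2. Keep one uniformly chosen successful trial.
3. Continue it at rate $\lambda_*$ until it has at least $n$ vertices, and keep a uniform $n$-subset.

A round fails with probability at most $e^{-Jp_0\theta}+\mathbb P_{\lambda_*}(t_0<\tau^o<\infty)/\theta$. Choose $J$ and $t_0$ so that this is at most $1/(4k)$. Then take $n$ so large that (4) holds and the superposition has mean size at most $n$.

Starting from $x$, perform up to $2k$ rounds. In the first round use a single trial from $x$, sped up by the factor $q$. This is allowed because $1\le q\le e^{2\kappa}$. The result is a family of load at most $n$, and all rounds succeed with probability at least $p_0\theta/2$.

Conditionally on success, the durations of the rounds are positive and i.i.d. Let $s_j$ be the time at which round $j$ ends, and let $T$ be a conditional median of $s_k$. Under this conditioning,
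$$\mathbb P(s_k\le T<s_{2k})\ge\tfrac12-\mathbb P(s_k<T)^2\ge\tfrac14.$$
Stop at time $T$. If $k$ rounds have been completed, keep a uniform vertex of the continuing set, or of a uniformly chosen living trial. Otherwise delete everything. A vertex remains with probability at least $p$.

Condition on the success and the durations of the first $k$ rounds. The trial selected in a round starts at a uniform point of the preceding $n$-set, because the selection does not depend on starting points. So the law of the final vertex is a row of $S\Gamma_1\cdots S\Gamma_k$, multiplied by an invariant sub-Markov kernel. Each $\Gamma_i$ is invariant and describes a uniform point of a random $n$-set. By Lemma 6 all entries are at most $C/(n\sqrt k)$. Take $m=n$ and $k$ large. ∎

Lemma 7 gives no control of $m$ in terms of $K$. We now obtain such control by iteration.

**Proposition 8.** For arbitrarily large integers $m$ there is an $(m,m^{100})$-walker at rate $e^{4\kappa}\lambda_*$. Its duration is at most $e^{m^2}$, and its kernel has operator norm at most $\|S\|^m$.

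*Proof.* Take an $(m,K)$-walker with kernel $\mu$, at a rate at least $e^{2\kappa}\lambda_*$, where $K$ is a large integer. Put
$$\kappa'=K^{-1/10},\qquad n=\lceil K^{2/5}m\rceil,\qquad k=K^{402}.$$
Consider the family consisting of an $S$-step, then the walker, then $\mathcal G_n$. From an $n$-set $D$, superpose it with $f=(\kappa'/m)1_D$.

Condition (4), with $\kappa'$ in place of $\kappa$, holds during the first two phases by the load bounds. During the third phase its left side is at most
$$\frac{\kappa'n}{m}\cdot\frac1{Km}\cdot C_0n\le\kappa'.$$
The mean size of the superposition is at most $C_0n^2/m\le Km$.

The number of copies ending in an $n$-set is Poisson with mean at least $cK^{3/10}$, independently of $D$. Keep one of them uniformly, and call this a round. Start from $x$ with $\mathcal G_n$, perform $k$ rounds, and keep a uniform vertex. This succeeds with probability at least $c_0(1-ke^{-cK^{3/10}})\ge p$.

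The resulting kernel is $\Gamma(S\mu\Gamma)^k$, where $\Gamma$ describes a uniform point of the final $n$-set of $\mathcal G_n$. By Lemma 6 its entries are at most $C/(nK^{201})\le1/(K^{201}m)$. We have built a $(Km,K^{200})$-walker, at the price of multiplying the rate by $e^{2\kappa'}$.

Start from Lemma 7 and iterate, so that $K_{j+1}=K_j^{200}$ and $m_{j+1}=K_jm_j$. If $K_0$ is large, then $\sum_jK_j^{-1/10}\le\kappa$. Since $m_j\le m_0K_j^{1/199}$, eventually $K_j\ge m_j^{100}$.

The durations satisfy $\log(1+T_{j+1})\le\log(1+T_j)+Cm_{j+1}$, so eventually $T_j\le e^{m_j^2}$. Finally, the kernel at stage $j+1$ is a product of contractions containing $K_j^{402}$ factors $S$, and eventually $K_j^{402}\ge m_{j+1}$. ∎

## 5. Expansion, and nonamenable graphs

### 5.1 Two inequalities on unimodular graphs

Let $G$ be unimodular. Take a walker from Proposition 8, with $m$ large and kernel $\mu_0$. At rate $\lambda$, define
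$$Q_t(f,g)=\mathbb P\big(\Pi(f)_t\cap\Pi(g)=\emptyset\big),$$
with independent initial and target sets. By (1), $Q_t$ is symmetric. Also $Q_0(f,g)\le e^{-\langle f,g\rangle/4}$ for $f,g\le1$.

By Lemma 4 there is $T_1\le e^{m^2}$ such that $\Pi(f)_{T_1}\succeq\Pi(pf\mu_0)$ for all $f\le\kappa/m$. In particular $B_{T_1}\succeq\Pi((p\kappa/m)1_B\mu_0)$. Duality then gives, for $f\le\kappa/m$,
$$\mathbb P(\Pi(f)_{T_1}\cap B=\emptyset)=\mathbb P(\Pi(f)\cap B_{T_1}=\emptyset)\le\exp\Big(-\frac{p\kappa}{4m}(f\mu_0^*)(B)\Big).$$
Take the geometric mean of the two bounds on this probability. With $\mu=(\mu_0+\mu_0^*)/2$ and $c_1=p\kappa/4$, we get
$$\Pi(f)_{T_1}\succeq\Pi\big((c_1/m)f\mu\big)\qquad(f\le\kappa/m).\tag{5}$$

Next let $N=m^4$ and $a=\kappa/(C_0N)$. Let $\Gamma_0$ be the Markov kernel of a uniform point of the final $N$-set of $\mathcal G_N$.

For $f,g\le a$, superpose $\mathcal G_N$ with intensity $f$. The $g$-mass of the final union has increments at most $1$ as a function of the Poisson process of $N$-sets. So Lemma 3(b) gives, for some $T_2\le e^{C_0N}$,
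$$Q_{T_2}(f,g)\le\exp\Big(-\sum_yg(y)\big(1-e^{-c_0N(f\Gamma_0)(y)/2}\big)\Big)\le\exp\big(-c_0N\langle f\Gamma_0,g\rangle/4\big).$$
For $f$ of infinite support this follows by monotone approximation. By symmetry of $Q$, we may replace $\Gamma_0$ by $\Gamma=(\Gamma_0+\Gamma_0^*)/2$.

Put $H=\Gamma\mu$, $b=c_1\kappa m^{-2}$ and $\Lambda=c_0c_1m^3/4$. Apply (5) first to $(\kappa/m)1_B$, and then to $g$ on the dual side. This yields the two inequalities
$$B_{T_1}\succeq\Pi(b1_B\mu),\tag{6}$$
$$Q_{T_1+T_2}(f,g)\le e^{-\Lambda\langle fH,g\rangle}\qquad(f,g\le a).\tag{7}$$
With $T=2T_1+T_2\le e^{m^5}$, they combine to give
$$\mathbb Ee^{-g(A_T)}\le\exp\big(-\Lambda\langle(b1_A\mu\wedge a)H,g\rangle\big)\qquad(g\le a).\tag{8}$$
The gain $\Lambda b$ is of order $m$.

### 5.2 Proof of Theorem 1 for nonamenable graphs

It suffices to find $a,T>0$ such that
$$\mathbb Ee^{-a|A_T|}\le e^{-2a|A|}\qquad\text{for all finite }A.\tag{9}$$
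Indeed, $e^{-a|A_{kT}|}$ is then a supermartingale, so $\mathbb P(\tau^A<\infty)\le e^{-a|A|}$. On nonempty sets each step gains a factor $e^{-a}$, so
$$\mathbb P(kT<\tau^A<\infty)\le\mathbb E\big[e^{-a|A_{kT}|};A_{kT}\ne\emptyset\big]\le e^{-ak}.$$

**Unimodular graphs.** Nonamenability gives $\|S\|<1$ [16, Chapter 6]. Since $z\wedge a\ge z-z^2/a$, for large $m$ we have
$$\sum_y(b1_A\mu\wedge a)(y)\ge b|A|-b^2\|S\|^{2m}|A|/a\ge b|A|/2.$$
So (8) with $g\equiv a$ gives (9).

For nonunimodular graphs, let $\Delta^*$ be the supremum of $\Delta$ over all vertices ever infected from $o$ at rate $\lambda_*$.

**Nonunimodular graphs with $\mathbb P(\Delta^*=\infty)>0$.** Work at rate $\lambda_*$. There is a bounded stopping time $\sigma_o$, invariant under the stabiliser of $o$, such that $\mathbb E\max\{\Delta(x):x\in A^o_{\sigma_o}\}\ge2$, where $\max\emptyset=0$. Define $\sigma_y$ by equivariance. Applying (3) to a uniformly chosen maximiser gives
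$$\sum_y\mathbb P(A^y_{\sigma_y}\cap B\neq\emptyset)\ge2|B|.$$
Put
$$\Phi(B)=\sum_y\mathbb E\int_0^{\sigma_y}1\{A^y_s\cap B\ne\emptyset\}\,ds.$$
Then $c|B|\le\Phi(B)\le C|B|$, where the upper bound uses (1) and (2).

The generator has the same effect on $1\{A\cap B\ne\emptyset\}$ in either variable. Dynkin's formula therefore gives $\mathcal L\Phi(B)\ge|B|\ge\Phi(B)/C$. So $P_s\Phi\ge e^{s/C}\Phi$, and for some $s$ we have $\mathbb E|B_s|\ge2|B|$ for all $B$. Lemma 3(a), applied to $a|B|$ with $a$ small, gives (9).

**Nonunimodular graphs with $\Delta^*<\infty$ almost surely.** Now Lemma 5 applies. Every vertex has a neighbour whose value of $\Delta$ is larger by a fixed factor. If vertices with $\Delta\ge\epsilon$ were infected at arbitrarily large times, Lévy's zero–one law would thus give $\Delta^*=\infty$. Hence the maximum of $\Delta$ over $A_t^o$ tends to $0$.

Given $K$, choose $t$ such that, with probability at least $\theta/2$, the set $A^o_t$ is nonempty and lies in $\{\Delta\le1/K\}$. On that event keep a uniform vertex, and otherwise delete everything. This family has some finite load $m\ge1$. By (3), the sum over starting points of the probability of ending at $o$ is at most $1/K$.

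Follow this family by $\mathcal G_N$ with $N=\lfloor mK/C_0\rfloor$, and superpose with $f=(\kappa/m)1_A$. Condition (4) holds in both phases. Lemma 3(b), applied to the size of the final union divided by $N$, gives
$$\mathbb Ee^{-|A_T|/N}\le\exp\big(-\kappa\theta c_0|A|/(8m)\big),$$
where $T$ is the total duration. For large $K$ this is (9) with $a=1/N$. ∎

## 6. A finite-size criterion on amenable graphs

From now on $G$ is amenable and the rate is $\lambda$. Write $\mathsf B(x,r)$ for graph balls. The process *confined* to a set uses only infection paths inside that set.

**Proposition 9.** For arbitrarily large $r$ there are a time $t_*>0$ and, for each $x$, an increasing class of configurations called *$x$-good*, with these properties.

1. Being $x$-good depends only on the intersection with $\mathsf B(x,r)$. This ball is $x$-good and $\emptyset$ is not.
2. If $A$ is $x$-good and $\operatorname{dist}(x,y)\le1$, then the process from $A$ confined to $\mathsf B(x,r)$ is $y$-good at time $t_*$ with probability at least $1-r^{-2}$.

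*Proof.* We use the objects of Section 5.1, with $m$ large.

**Step 1: comparison with a truncated branching random walk.** Put $R=\Lambda b\asymp m$ and $a'=\Lambda a^2\asymp m^{-5}$. For finite $A$, define a Markov chain of finite measures by
$$\eta_0=a1_A,\qquad\eta_{j+1}\sim\mathrm{Poi}\big((R\eta_j\mu\wedge a')H\big).$$
Put $w_j=(b/a)\eta_j\mu\wedge a$, so that the intensity of $\eta_{j+1}$ is $\Lambda a\,w_jH$.

We claim that $A_{T_1+jT}\succeq\Pi(w_j)$, where the right side is a mixture over $w_j$. For $j=0$ this is (6). Given $\eta_j$, we use (1), (6) and (7) to obtain
$$\begin{aligned}\mathbb P(\Pi(w_j)_T\cap B=\emptyset)&\le Q_{T_1+T_2}(w_j,\,b1_B\mu\wedge a)\\&\le\exp\big(-\Lambda a\langle w_jH,\,1-e^{-(b/a)1_B\mu}\rangle\big)\\&=\mathbb Ee^{-(b/a)\langle\eta_{j+1},1_B\mu\rangle}\le\mathbb Ee^{-w_{j+1}(B)}.\end{aligned}$$
This proves the claim. One more use of (7), followed by Jensen's inequality, gives for every finite $F$, $j\ge1$ and $s\in[0,1]$
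$$\mathbb Ee^{-as|A_{jT}\cap F|}\le\mathbb Ee^{-s\eta_j(F)}.\tag{10}$$

**Step 2: choice of a finite set.** The kernel $\pi=\mu H=\mu\Gamma\mu$ is symmetric, invariant and Markov, with entries at most $m^{-100}$. Write $\pi(D,D')=\sum_{x\in D,\,y\in D'}\pi(x,y)$ and
$$\varphi(s)=s/2-s^{39/40}/4.$$
By amenability, some finite nonempty $F$ has $\pi(F,F)\ge\varphi(|F|)$. Choose such an $F$ of minimal size $n$, with $o\in F$. Then $n\ge m^{100}/4$. For $D\subset F$ with $1\le|D|\le n/2$, minimality gives
$$2\pi(D,F\setminus D)\ge\varphi(n)-\varphi(|D|)-\varphi(n-|D|)\ge|D|^{39/40}/160.\tag{11}$$
In particular $\pi(x,F)\ge c$ for all $x\in F$.

Let $W(x,y)=\pi(x,y)/\pi(x,F)$ for $x,y\in F$. This chain is reversible with respect to a measure comparable to counting measure, so $\|W^j\|\le C$. The isoperimetric inequality (11) has dimension $40$, and the standard heat kernel bound [17] gives
$$W^j(x,y)\le C(j^{-20}+1/n)\qquad(j\ge1).\tag{12}$$
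The cited bound is for lazy chains. It transfers to $W$ by Cauchy–Schwarz and the inequality $W^{2j}(x,x)\le2(\frac{I+W}2)^{2j}(x,x)$.

Put $J=\lceil n^{1/20}\rceil$, and note that $m^6J\le n^{1/8}$.

**Step 3: a Lyapunov function.** For $u\ge0$ supported on $F\cap\operatorname{supp}\eta$, let $|u|$ be its total mass, and define
$$\mathcal E_\eta(u)=\sum_x\frac{u(x)^2}{\eta(x)}+m^6\sum_{j=0}^{J-1}\|uW^j\mu\|^2,\qquad\Psi(\eta)=\max_u\big(2|u|-\mathcal E_\eta(u)\big).$$
The function $\Psi$ is increasing and $\Psi(0)=0$. Adding mass $s$ at $x$ increases $\Psi$ by at most $s$: split $u(x)$ in the ratio $\eta(x):s$, discard the second part $z$, and use $2z-z^2/s\le s$. In particular $\Psi$ is continuous, its increments are at most $1$, and $\Psi(\eta)\le\eta(F)$. By scaling, a maximiser satisfies $\Psi(\eta)=|u|=\mathcal E_\eta(u)$.

Let $v=R\eta\mu\wedge a'$ and $\eta'\sim\mathrm{Poi}(vH/2)$. We claim that
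$$\mathbb E\Psi(\eta')\ge(1+c/J)\min(\Psi(\eta),\sqrt n).\tag{13}$$
By decreasing $\eta$, we may assume that it is supported on $F$ and that $\Psi(\eta)\le\sqrt n$. Let $u$ be a maximiser, and put $\psi=(u/\pi(\cdot,F))\mu\le Cu\mu$.

Realise $\eta'$ on $F$ through a Poisson process of pairs $(z,y)\in V\times F$ with intensity $v(z)H(z,y)/2$. Give each pair the weight $2\psi(z)/v(z)$, and let $u'(y)$ be the total weight at $y$. Then
$$\mathbb Eu'=(\psi H)1_F=uW,\qquad\mathbb E|u'|=|u|.$$

Let $\mathcal V$ be the expected sum of squared weights. Cauchy–Schwarz gives $(u\mu)^2\le(\eta\mu)\cdot((u^2/\eta)\mu)$ pointwise. Therefore
$$\mathcal V\le2\sum_z\frac{\psi(z)^2}{v(z)}\le\frac CR\sum_x\frac{u(x)^2}{\eta(x)}+\frac C{a'}\|u\mu\|^2\le\frac{\mathcal D}4,$$
where $\mathcal D=\sum_xu(x)^2/\eta(x)+m^6\|u\mu\|^2$.

By Cauchy–Schwarz again, $\mathbb E\sum_yu'(y)^2/\eta'(y)\le\mathcal V$. The Poisson variance formula gives
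$$\mathbb E\|u'W^j\mu\|^2\le\|uW^{j+1}\mu\|^2+\mathcal V\max_{y,z}(W^j\mu)(y,z).$$
By (12), for $j<J$ the last maximum is at most $\min(m^{-100},Cj^{-20})$. These bounds sum to less than $m^{-6}$. Also $\|uW^J\mu\|^2\le C|u|^2/n$. Summing over $j$, we obtain
$$\mathbb E\mathcal E_{\eta'}(u')\le2\mathcal V+m^6\sum_{j=1}^J\|uW^j\mu\|^2\le\mathcal E_\eta(u)-\frac{\mathcal D}2+\frac{Cm^6|u|^2}n.$$

For $j\ge1$ we have $\|uW^j\mu\|\le C\|\psi\|\le C\|u\mu\|$. Hence $\mathcal D\ge c\,\mathcal E_\eta(u)/J$, and
$$\mathbb E\Psi(\eta')\ge\Psi(\eta)+c\Psi(\eta)/J-Cm^6\Psi(\eta)^2/n.$$
Since $\Psi(\eta)\le\sqrt n$ and $m^6J\le n^{1/8}$, this proves (13).

**Step 4: return to the contact process.** By (13) and Lemma 3(b), for $s\in[0,1]$,
$$\mathbb E\big[e^{-s\Psi(\eta_{j+1})}\mid\eta_j\big]\le e^{-s(1+c/J)\Psi(\eta_j)}+e^{-s\sqrt n}.$$
Put $s_0=n^{-1/6}$, $k=\lceil n^{1/10}\rceil$ and $\varepsilon=2ke^{-n^{1/3}}$. Iterate this inequality, replacing $s$ by $\min(1,s(1+c/J))$ each time. Since $s_0(1+c/J)^k\ge1$, we get
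$$\mathbb Ee^{-s_0\Psi(\eta_j)}\le e^{-\Psi(\eta_0)}+\varepsilon\qquad(k\le j\le2k).$$
Testing with multiples of $u=\eta_01_F$ gives $\Psi(\eta_0)\ge c\eta_0(F)/(m^6J)\ge8s_0\eta_0(F)$. With $\beta=as_0\ge n^{-1/4}$, inequality (10) now yields
$$\mathbb Ee^{-\beta|A_{jT}\cap F|}\le e^{-8\beta|A\cap F|}+\varepsilon\qquad(k\le j\le2k).\tag{14}$$

**Step 5: moving to a neighbour.** Let $F_x$ be the image of $F$ under an automorphism taking $o$ to $x$. Put $U_x(A)=e^{-\beta|A\cap F_x|}$ and $t=2kT+1$. During the first unit of time, each infected vertex avoids recovery independently with probability $1/e$. Since $8/e>2$ and $\beta$ is small, (14) gives
$$P_tU_x\le U_x^2+\varepsilon.\tag{15}$$

Join $z,z'\in F$ when $\pi(z,z')\ge n^{-3}$. The remaining pairs carry total mass at most $1/n$. So by (11), every $D\subset F$ with $|D|\le n/2$ has at least $c|D|^{39/40}$ neighbours in $F\setminus D$. This graph therefore has diameter at most $Cn^{1/40}\le k$.

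Applying (8) with $A=\{z\}$ and $g=a1_{\{z'\}}$, and then Jensen's inequality, gives $\mathbb P(z'\in A^z_T)\ge\pi(z,z')$. By (2), joined vertices are thus within distance $CT+3\log n$ in $G$. Hence $F$ has diameter at most $Ck(T+\log n)$ in $G$.

Suppose $A$ meets $F_x$ and $\operatorname{dist}(x,y)\le1$. Follow a shortest path of joined vertices to $x$, and then step to $y$. This shows that $\mathbb P(y\in A_{jT+1})\ge cn^{-3j}$ for some $j\le Cn^{1/40}$. Applying (14) to the remaining time $(2k-j)T$ gives
$$P_tU_y(A)\le1-\delta,\qquad\text{where }\delta=e^{-n^{1/20}}.$$
If $A$ misses $F_x$, then $U_x(A)=1$. Since $\min(z^2,1-\delta)\le(1-\delta/2)z$, we deduce from (15) that, for all configurations,
$$P_tU_y\le(1-\delta/2)U_y+U_x+\varepsilon.\tag{16}$$

Call $A$ *$x$-good* if $U_x(A)\le\sqrt\varepsilon$. The set $F_x$ is $x$-good, because $\beta n\ge n^{3/4}$.

Start from an $x$-good set, and delete everything outside $F_x\cup F_y$ at each multiple of $t$. By (15), the mean of $U_x$ after $i\ge1$ steps is at most $(i+1)\varepsilon$. By (16), the mean of $U_y$ after $L=\lceil n/\delta\rceil$ steps is at most $CL^2\varepsilon$. So at time $t_*=Lt$ the process fails to be $y$-good with probability at most $CL^2\sqrt\varepsilon\le e^{-n^{1/4}}$.

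Finally take $r=\lceil e^{n^{1/5}}\rceil$. Since $T\le e^{n^{1/10}}$, both $t$ and the diameter of $F$ are $o(r)$. By (2), this process leaves $\mathsf B(x,r)$ before time $t_*$ with probability at most $2nLe^{-r/2}$. The two errors sum to less than $r^{-2}$. ∎

## 7. Block arguments

We use oriented site percolation in which an open site $(i,k)$ leads to $(j,k+1)$ whenever $|j-i|\le1$. Here $i$ ranges over $\mathbb Z$, $\mathbb N$ or a finite interval. Besides standard properties of independent percolation with density close to $1$ [7, 9], we need the usual contour estimate.

**(P)** *On $\mathbb Z$ or $\mathbb N$, suppose that every set of $\ell$ sites is entirely closed with probability at most $\epsilon_0^\ell$, where $\epsilon_0$ is a small absolute constant. Then, for finite $D$, the cluster of $D\times\{0\}$ is finite and reaches level $k$ with probability at most $e^{-|D|-k}$.*

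Indeed, the outer boundaries of the components of such a cluster have some total length $\ell\ge|D|+k$. They can be chosen in at most $C^\ell$ ways, and they force $c\ell$ specified sites to be closed.

### 7.1 Proof of Theorem 2 and the time estimate

Every vertex lies on a bi-infinite geodesic. Fix such a geodesic $(x_i)$, and take $r$ large in Proposition 9. Call $(i,k)$ *occupied* if the process is $x_{ir}$-good at time $krt_*$.

Apply Proposition 9 a total of $r$ times for each of the three successors of an occupied site. With probability at least $1-3/r$, all three become occupied through paths that stay in $\mathsf B(x_{ir},2r)$ and within distance $r$ of the geodesic. Declare $(i,k)$ open if this happens, or if it is unoccupied.

Given the past, the sites of a row form a $4$-dependent field. So for large $r$ the hypothesis of (P) holds. By [14], the open sites also dominate independent percolation of density close to $1$. Fix such an $r$. This proves part 2 of Theorem 2.

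For the time estimate, choose any infected vertex $x$. With probability at least $c$, the ball $\mathsf B(x,r)$ is fully infected one time unit later. If so, start the percolation along a geodesic through $x$.

By (P), this attempt lasts forever with probability bounded below, and otherwise fails at a stopping time with a uniform exponential tail. After a failure, try again if the process is still alive. On $\{\tau^A<\infty\}$, the time $\tau^A$ is at most the total duration of the failed attempts. This proves the second bound of Theorem 1.

By [13, Theorem I.1.12], complete convergence follows from two conditions:

- (a) almost surely on survival, every vertex is infected at arbitrarily large times;
- (b) $\lim_{n\to\infty}\liminf_{t\to\infty}\mathbb P\big(\mathsf B(o,n)_t\cap\mathsf B(o,n)\ne\emptyset\big)=1$.

Start the independent percolation from $[-\ell,\ell]$. At each sufficiently late level, its cluster has at least $\sqrt\ell$ sites in $[-\ell,\ell]$, with probability tending to $1$ as $\ell\to\infty$. With high probability, one of the corresponding infected vertices does not recover during the next $rt_*$ time units. This proves (b).

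By (b), the process survives strongly. Transitivity and Lévy's zero–one law then give (a). This completes the proof of Theorem 2. ∎

### 7.2 The volume estimate

It remains to prove the first bound of Theorem 1 for amenable $G$. The *tube* of a geodesic segment is its $r$-neighbourhood. In an interval, independent oriented percolation of high density spreads linearly and survives for an exponentially long time. So Section 7.1 gives the following, uniformly over segments of length between $L/2$ and $L$.

- (i) From any nonempty subset of the tube, the confined process infects any prescribed vertex of the tube within time $CL$ with probability at least $c$.
- (ii) For every $\epsilon>0$ there is $\ell_0$ such that the following holds for large $L$. Call the $r$-neighbourhood of the middle $\ell_0$ vertices the *seed*. Started from the seed, the confined process survives until time $2L^{10}$ with probability at least $1-\epsilon^2$.

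Fix $\epsilon$ small, then $\ell_0$, then $L$ large, all independently of $A$.

**A tree of segments.** Cut a geodesic ray into segments of length $L$. While some vertex of $A$ is at distance at least $L$ from the union of the segments, add the first $L$ steps of a shortest path from the union to that vertex. Attach the new segment to a segment containing its starting point. This procedure terminates, and it produces a tree of edge-disjoint segments.

Along each segment, the distance from all earlier segments increases by one at each step. Delete the first $2r+1$ vertices of each segment, and call the tube of what remains its *cell*. The cells are pairwise disjoint, and each has a seed as in (ii).

Enumerate the segments as $I_0,I_1,\dots$ so that consecutive ones are at tree distance at most $3$. This is possible because the cube of a finite tree has a Hamiltonian path between any two distinct vertices [20]; after that path, follow the ray.

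Let $\Omega_i$ be the union of the tubes of segments within tree distance $3$ of $I_i$. Each tube meets at most $CL$ others, so each $\Omega_i$ meets at most $(CL)^7$ others. Colour the indices with $L^8$ colours so that regions of the same colour are disjoint. Divide time into periods of length $L^{10}$, and each period into slots of length $L^2$, one for each colour.

**A second percolation.** Call a configuration *$i$-stable* if the process from it, confined to cell $i$, survives for time $L^{10}$ with probability at least $1-\epsilon$. Declare $(i,k)$ closed if the process is $i$-stable at the start of period $k$ but is not $j$-stable at its end, for some $j$ with $|j-i|\le1$. In that case one of three events occurs.

1. The process confined to cell $i$ from the start of the period dies during the period.
2. It is alive at the end of the slot of $i$, but its descendants within $\Omega_i$ during that slot never fill seed $j$.
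3. Start from seed $j$ at the first time in the period when it is fully infected. The process confined to cell $j$ ceases to be $j$-stable within time $L^{10}$.

Condition on the past before the period, and fix the offset $j-i$.

Events of the first kind have probability at most $\epsilon$, and are independent because the cells are disjoint.

For the second kind, apply (i) along at most four tubes. While the process in cell $i$ is alive, this gives a chance $c(\ell_0)>0$ of filling the seed in each time interval of length $CL$. So the probability, given the past before the slot, is at most $\epsilon$ for large $L$. Events in the same slot are conditionally independent.

Events of the third kind have probability at most $\epsilon$, by (ii) and the strong Markov property. They are contained in independent events with this bound, because the Poisson clocks of disjoint cells remain independent when each cell's clocks are shifted by a stopping time.

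There are at most nine combinations of kind and offset. So any $\ell$ sites of a row are all closed with conditional probability at most $9^\ell\epsilon^{\ell/9}$, and (P) applies.

**Conclusion.** Every vertex of $A$ is within distance $3L$ of a seed. Choose $c|A|$ vertices of $A$ at mutual distances greater than $10L$. In unit time, each independently fills a distinct seed with probability at least $c$. Start the percolation at time $1$ from the set $D$ of these filled seeds. By (P),
$$\mathbb P(\tau^A<\infty)\le\mathbb Ee^{-|D|}\le e^{-c|A|}.$$
This completes the proof of Theorem 1. ∎

## References

1. M. Aizenman, P. Jung, On the critical behavior at the lower phase transition of the contact process, *ALEA* 3 (2007).
2. S. A. Bethuelsen, On projections of the supercritical contact process: uniform mixing and cutoff phenomenon, arXiv:1810.06840.
3. C. Bezuidenhout, G. Grimmett, The critical contact process dies out, *Ann. Probab.* 18 (1990).
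4. R. Burton, M. Keane, Density and uniqueness in percolation, *Comm. Math. Phys.* 121 (1989).
5. T. Coulhon, L. Saloff-Coste, Isopérimétrie pour les groupes et les variétés, *Rev. Mat. Iberoam.* 9 (1993).
6. S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov, V. Tassion, Supercritical sharpness of percolation, arXiv:2603.03257.
7. R. Durrett, Oriented percolation in two dimensions, *Ann. Probab.* 12 (1984).
8. R. Durrett, D. Griffeath, Supercritical contact processes on $\mathbb Z$, *Ann. Probab.* 11 (1983).
9. R. Durrett, R. Schonmann, The contact process on a finite set II, *Ann. Probab.* 16 (1988).
10. D. Griffeath, The binary contact path process, *Ann. Probab.* 11 (1983).
11. G. Grimmett, J. Marstrand, The supercritical phase of percolation is well behaved, *Proc. Roy. Soc. London A* 430 (1990).
12. J. Komlós, E. Szemerédi, Topological cliques in graphs II, *Combin. Probab. Comput.* 5 (1996).
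13. T. Liggett, *Stochastic Interacting Systems: Contact, Voter and Exclusion Processes*, Springer, 1999.
14. T. Liggett, R. Schonmann, A. Stacey, Domination by product measures, *Ann. Probab.* 25 (1997).
15. R. Lyons, Phase transitions on nonamenable graphs, *J. Math. Phys.* 41 (2000).
16. R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.
17. B. Morris, Y. Peres, Evolving sets, mixing and heat kernel bounds, *Probab. Theory Related Fields* 133 (2005).
18. R. Pemantle, A. Stacey, The branching random walk and contact process on Galton–Watson and nonhomogeneous trees, *Ann. Probab.* 29 (2001).
19. M. Salzano, R. Schonmann, The second lowest extremal invariant measure of the contact process, *Ann. Probab.* 25 (1997).
20. M. Sekanina, On an ordering of the set of vertices of a connected graph, *Publ. Fac. Sci. Univ. Brno* 412 (1960).
21. J. Swart, The contact process seen from a typical infected site, *J. Theoret. Probab.* 22 (2009).
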